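# The diameter of the diffeomorphism group of a three-manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine whether the diffeomorphism group of a closed three-manifold $M$ has zero, finite or infinite diameter, for every right-invariant $W^{s,p}$-metric with $s\ge0$ and $1<p<\infty$. The answer depends on $M$ only when $3/p<s<1+3/p$. In that range the diameter is finite if and only if $\pi_1(M)$ is finite. The main step is topological. Given a finite cover by balls of a three-manifold with finite fundamental group, such as the Poincaré sphere, we show that every diffeomorphism isotopic to the identity is a product of boundedly many diffeomorphisms supported in these balls. It follows that $\operatorname{Homeo}_0(M)$ is coarsely bounded exactly when $\pi_1(M)$ is finite.

## 1 Introduction and main results

A Sobolev norm on the vector fields of a closed connected manifold $M$ assigns a length to every isotopy. On the identity component $\operatorname{Diff}(M)$ of the diffeomorphism group this defines the right-invariant distance
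$$\operatorname{dist}_{s,p}(\varphi_0,\varphi_1)=\inf\int_0^1\|\partial_t\varphi_t\circ\varphi_t^{-1}\|_{W^{s,p}}\,dt .$$
Such distances are basic in shape analysis and geometric hydrodynamics.

Bauer and Maor [BM] asked when the diameter $\operatorname{diam}_{s,p}\operatorname{Diff}(M)$ is finite. In dimension $n$ they proved that it is infinite for $s\ge1+n/p$, and finite on spheres for $s<1+1/p$. They left open the intermediate exponents and the role of the topology of $M$. We answer both questions in dimension three.

**Theorem 1.1.** *Let $M$ be a closed connected three-manifold, $s\ge0$ and $1<p<\infty$. Then $\operatorname{diam}_{s,p}\operatorname{Diff}(M)$ is*

1. *zero if $s\le 3/p$ and $s<1$;*
2. *positive and finite if $1\le s\le 3/p$;*
3. *positive if $3/p<s<1+3/p$, and in this range finite if and only if $\pi_1(M)$ is finite;*
4. *infinite if $s\ge 1+3/p$.*

Item 1 and the positivity statements are known, see [JM], and item 4 is from [BM]. The main new point is finiteness in item 3.

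Following [BM], we say that $M$ has the *uniform fragmentation property* if, for a finite cover of $M$ by balls, every element of $\operatorname{Diff}(M)$ is a product of a bounded number of diffeomorphisms, each supported in one of the balls.

**Theorem 1.2.** *A closed connected three-manifold has the uniform fragmentation property if and only if its fundamental group is finite.*

A topological group is *coarsely bounded* if each of its continuous isometric actions has bounded orbits.

**Corollary 1.3.** *For a closed connected three-manifold $M$, the group $\operatorname{Homeo}_0(M)$ is coarsely bounded if and only if $\pi_1(M)$ is finite. In that case every isometric action of this group, continuous or not, has bounded orbits.*

### 1.1 Previous results

Burago, Ivanov and Polterovich [BIP] proved that every conjugation-invariant norm on $\operatorname{Diff}(M)$ is bounded when $M$ is a closed three-manifold. Thus boundedly many factors suffice if the balls may depend on the diffeomorphism. We use this result, but it gives no control on how the balls sit in $M$.

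Fragmentation with respect to a fixed cover was studied for surfaces by Militon [Mi]. Mann and Rosendal [MR] showed that it determines the large-scale geometry of $\operatorname{Homeo}_0(M)$, and that this group is unbounded when $\dim M\ge2$ and $\pi_1(M)$ is infinite. For spheres it is bounded [CF, MR]. Rosendal [Ro] records the case of all other manifolds with finite fundamental group as open. Finiteness of $\pi_1$ is not sufficient in every dimension: the group of $\mathbb{RP}^2$ is unbounded [Bö].

### 1.2 Main ideas in the proofs

Theorem 1.2 reduces to shrinking an arbitrarily long arc into a ball at bounded cost. When $\pi_1(M)$ is finite, a homotopy can do this. In dimension three, however, the homotopy passes the arc through itself, and undoing these crossings creates new ones. We prove instead that long isotopies can be sped up by any prescribed factor, at an additive cost. There are two ingredients.

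The first is a *universal pair of balls*. Any two balls that overlap along disjoint tubes can be moved into two fixed balls by a single diffeomorphism. We encode such a pair by a graph, in which crossing changes are allowed at the price of adding edges. We then move the graph back and forth across a Heegaard surface. At each passage an edge has two routes available, and a weighted average of their lengths gives a gain. This is a combinatorial form of the Gauss–Bonnet formula. It uses both the positive Euler characteristic of the base of the Seifert fibration and its nonzero Euler number.

The second ingredient is that, for every $\Lambda$, there is one pair of balls in which $\Lambda$ consecutive steps of an isotopy can be performed with boundedly many factors. Conjugating this pair into the universal one is expensive, but the price is paid only once.

### 1.3 Some open questions

- Our proof uses the classification of three-manifolds with finite fundamental group. Is there a proof that uses only the finiteness of $\pi_1(M)$?
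- The constants we obtain are very large. How does the diameter of $\operatorname{Diff}(S^3/\Gamma)$ depend on $\Gamma$?

**The structure of this paper.** Section 2 reduces the problem to arcs. Section 3 constructs the universal pair, and Section 4 deduces uniform fragmentation. Section 5 proves Theorem 1.1 and Corollary 1.3.

## 2 The fragmentation norm

Balls are closed and smoothly embedded, with corners rounded when necessary. A *curve* is an embedded circle. A diffeomorphism is *supported in* $U$ if it is the time-one map of an isotopy with compact support in the interior of $U$. These diffeomorphisms form the group $\operatorname{Diff}_c(U)$.

Fix a finite family $\mathcal U$ of balls whose interiors cover $M$. Let $\|f\|$ be the least number of factors, each supported in a member of $\mathcal U$, needed to write $f\in\operatorname{Diff}(M)$. It is finite by the fragmentation lemma [Ba]. We use two elementary facts.

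- **(F1)** For every ball $B$, the norm is bounded on $\operatorname{Diff}_c(B)$, because $B$ can be moved into a member of $\mathcal U$. In particular, different covers give equivalent norms.
- **(F2)** A diffeomorphism supported in a disjoint union of sufficiently small balls has norm at most $|\mathcal U|$.

**Lemma 2.1.** *There is $k=k(M)$ with the following property. For every $f\in\operatorname{Diff}(M)$ there are embedded arcs $\gamma_1,\dots,\gamma_k$ such that, for any neighborhoods $V_i$ of $\gamma_i$,*
$$f=b_0f_1b_1\cdots f_kb_k,\qquad \|b_i\|\le k,\quad f_i\in\operatorname{Diff}_c(V_i).$$

*Proof.* Let $S\ne\mathrm{id}$ be the time-one map of a compactly supported field $\rho\,\partial_3$ in a chart. The group $\operatorname{Diff}(M)$ is simple [Ba], and all conjugation-invariant norms on it are bounded [BIP, Theorem 1.11(iii)]. Hence $f$ is a product of boundedly many conjugates $hS^{\pm1}h^{-1}$.

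Fix $h$. Choose a partition of unity in $(x_1,x_2)$ subordinate to three families of disjoint discs of diameter $\varepsilon$. It gives $S=S_1S_2S_3$, where each $S_i$ is supported in disjoint thin columns.

Let $c$ contract the columns of $S_i$ radially into a prescribed neighborhood of their axes. By a partition of unity in $x_3$, we can take $c$ to be a product of two maps, each supported in disjoint balls of diameter $O(\varepsilon)$. If $\varepsilon$ is small in terms of $h$, then (F2) gives $\|hch^{-1}\|\le2|\mathcal U|$.

Conjugation by $hch^{-1}$ moves the support of $hS_ih^{-1}$ as close as we like to the images of the axes. These images lie on a single embedded arc. ∎

## 3 A universal pair of balls

Throughout this section $\pi_1(M)$ is finite.

### 3.1 Theta graphs

A pair of sets $(A,B)$ is *dominated* by $(A',B')$ if some $g\in\operatorname{Diff}(M)$ satisfies $g(A)\subset A'$ and $g(B)\subset B'$. No bound on $\|g\|$ is required.

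A *theta graph* $\Theta$ consists of two disjoint balls $E_-,E_+$, called the *roots*, and finitely many disjoint arcs from $E_-$ to $E_+$, called the *edges*. Thicken the edges to tubes and put
$$A_\Theta=E_-\cup\text{tubes},\qquad B_\Theta=E_+\cup\text{tubes}.$$
Both sets are balls. Domination of theta graphs refers to these pairs.

Isotopy, adding an edge, and merging parallel edges all lead to dominating graphs. Endpoints of edges may slide on the roots. By an isotopy, the overlap $A_\Theta\cap B_\Theta$ can be compressed into any chosen short segment of each tube.

**Theorem 3.1.** *There is a theta graph in $M$ that dominates every theta graph in $M$.*

**Lemma 3.2.**

1. *Let $A,B$ be regular neighborhoods of two trees that meet in finitely many points, with $A\cap B$ a union of small balls around these points. Then $(A,B)$ is dominated by a theta graph.*
2. *Let $x\in e$ and $y\in e'$ be points on edges of $\Theta$, with $x$ before $y$ if $e=e'$. Make a crossing change between $x$ and $y$. Add an edge that runs parallel to $e$ from $E_-$ to $x$, and then parallel to $e'$ from $y$ to $E_+$. The resulting graph dominates $\Theta$.*

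*Proof.* (1) On the boundary of each component $C$ of $A\cap B$, choose a circle separating the branches of $A$ from those of $B$. Add to $A$ a thin outer collar of the hemisphere containing its branches, and do the same for $B$. Now $C$ meets the rest of each enlarged ball in a single disc. So we have a theta graph whose tubes are the balls $C$.

(2) Compress the overlaps so that only $A_\Theta$ is present near $x$ and only $B_\Theta$ near $y$. Bring $x$ and $y$ together, and add a small ball $C$ around them to both sets. Apply (1), choosing the hemispheres so that the two strands pass $C$ on the sides opposite to their original ones. Shrinking the roots back along the edges gives the graph described, with $C$ as the tube of the new edge. ∎

It does not matter which parallel copies are used in (2), since braiding between parallel strands can be undone at the roots.

### 3.2 Crossing a Heegaard surface

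Write $M=N_0\cup(F\times[0,1])\cup N_1$, where $N_i$ is a handlebody cut into balls by a system of discs $\mathcal D_i$. Extend these discs through the collar $F\times[0,1]$.

As roots we take $D_\pm\times[0,1]$, where $D_\pm\subset F$ are small discs missing both systems. The *cells* of $N_i$ are the balls obtained by removing the roots from $N_i\cup(F\times[0,1])$ and cutting along $\mathcal D_i$. The discs cut a transverse path into *pieces*.

**Words.** Some discs are designated as *handle discs*. Fix $\delta>0$ and positive multiples $a,R$ of $\delta$. A *word* in $\mathcal W_i(T,a,R)$ is a schedule for travelling through the cells of $N_i$ from $E_-$ to $E_+$ within time $T$, subject to these rules:

- crossing a handle disc takes time $a$ and starts at a multiple of $R$;
- crossing any other disc takes time $\delta$ and starts at a multiple of $\delta$;
- waiting in a cell is allowed.

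The set $\mathcal W=\mathcal W_i(T,a,R)$ is finite. A path *follows* a word if it crosses the same discs in the same order and directions. A theta graph *follows* $\mathcal W$ if each edge lies in $N_i\cup(F\times[0,1])$ and follows an assigned word of $\mathcal W$. After an isotopy, every theta graph follows $\mathcal W_i(T,a,R)$ for some $T$.

Order the words lexicographically. At the first time two words differ, waiting is smaller than crossing, and the possible crossings are ordered arbitrarily.

Each visit of a word to a cell has an entry time and an exit time, the last exit time being $\infty$. Suppose $w$ and $w'$ visit the same cell, and $w$ enters no later than $w'$ exits. Their *splice* follows $w$ into the cell, waits, and then continues as $w'$. It belongs to $\mathcal W$, and it is a word for the new edge in Lemma 3.2(2). We need the following observation.

> **(∗)** If $w'\le w$, and the two visits are not the same visit of the same word, then one of the two splices is defined and smaller than $w$.

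If the exit times differ, begin with the word that exits first. The splice waits when that word moves, so it is smaller. This choice also respects the restriction on self-crossings in Lemma 3.2(2). If the exit times agree, then $w'<w$. In that case begin with $w'$ if the words differ before that time, and with $w$ otherwise.

**Lifts.** A *lift* of $w$ is a generic path in $F\setminus(D_-\cup D_+)$, from $\partial D_-$ to $\partial D_+$, that follows $w$ and whose pieces are simple. The *descending arc* over a path in $F$ is obtained by letting the collar coordinate move strictly towards $N_i$ along the path. Homotopic paths have isotopic descending arcs.

**Lemma 3.3.** *Choose a lift $c_w$ for every $w\in\mathcal W$. Place their descending arcs in disjoint slices of the collar, with larger words farther from $N_i$. The resulting theta graph dominates every theta graph that follows $\mathcal W$.*

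*Proof.* We remove the words in decreasing order, as in a Gröbner basis reduction. Let $w$ be the largest word. Let $e$ be its descending arc, with pieces $e_1,\dots,e_n$. Each $e_j$ is unknotted in its cell, because the pieces of $c_w$ are simple.

**Step I: making all edges with word $w$ parallel to $e$.** Suppose these edges are already parallel to $e$ along $e_1,\dots,e_{j-1}$. Identify the cell of $e_j$ with a cylinder in which $e_j$ is vertical, and whose top is a small disc around the endpoint of $e_j$. After an isotopy, the $j$-th pieces of the $w$-edges end in the top, and no other piece meets it.

Let $\gamma$ be one of these pieces. Let $\gamma_r$ consist of $\gamma|_{[0,r]}$ followed by a vertical segment to the top. Decrease $r$ from $1$ to $0$, dragging the rest of the edge along just beyond the top. Crossing changes occur only when $\gamma(r)$ passes under a strand, and we perform them by Lemma 3.2(2).

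- If the strand is not the $j$-th piece of a $w$-edge, (∗) lets us add an edge with a smaller word.
- If it is such a piece $\gamma'$, we add the edge that follows $\gamma'$ and then the vertical segment. Its word is $w$, and its $j$-th piece is a copy of some $\gamma'_{r'}$. We leave it in place until the deformation of $\gamma'$ reaches $r'$, and then move the two together.

All pieces in the cell consist of vertical segments and parallel copies of parts of the original pieces. So the crossing changes take place at the finitely many crossings of the original projection, where finitely many strands pass finitely many others.

Once each original $\gamma$ has been treated, all $j$-th pieces of $w$-edges are parallel to $e_j$. After the last cell we merge the $w$-edges into the single edge $e$. If there was no $w$-edge, we simply add $e$.

**Step II: separating $e$ from the other edges.** Regard $N_i$ as lying below the collar. An *obstruction* is a point of another edge lying directly above a point of $e$. If there are no obstructions, all other edges can be pushed down out of the slice containing $e$.

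An obstruction is removed by a crossing change with $e$. The added edge inherits some of the remaining obstructions of the obstructed edge. It also has new ones, where its part parallel to $e$ passes over double points of $c_w$.

First remove the original obstructions and their inherited copies, using (∗). Each move replaces one edge by two edges with fewer such obstructions, so this terminates.

Every remaining obstruction lies on a copy of part of some $e_j$, above a piece $e_k$. We have $k>j$, because $e$ descends and the pieces of $c_w$ are simple. By the definition of splices, the visit containing the obstruction is entered no later than $w$ exits its $j$-th visit.

Remove such an obstruction by adding the edge that follows the obstructed edge and then follows $e$ from $e_k$ on. The property of entry times is preserved. The new word is smaller than $w$: it begins like a word smaller than $w$, and then waits through a time at which $w$ moves.

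The new obstructions lie above pieces $e_l$ with $l>k$. Give an obstruction above $e_k$ the weight $Z^{n-k}$, where the integer $Z$ exceeds the number of double points of $c_w$. Each move replaces one edge by two edges, each of smaller total weight. So this process also terminates.

All edges other than $e$ now have smaller words and can be pushed below its slice. Repeat with the next word in the smaller handlebody. ∎

If each $c_w$ is homotopic to a path following a word of a set $\mathcal W'$ for $N_{1-i}$, then the graph of Lemma 3.3 follows $\mathcal W'$ after an isotopy.

To prove Theorem 3.1, it therefore suffices to show that every theta graph is dominated by one following a fixed set of words that have lifts. One more application of Lemma 3.3 then gives a fixed graph.

By geometrization [MT] and the classification of spherical space forms [Or], there are two cases. Either $M$ is a lens space, possibly $S^3$, or $M$ has a fixed-point-free circle action with quotient $S^2$ and three exceptional orbits. In the second case their orders are $d_0,d_1,2$, where
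$$(d_0,d_1)=(n,2),\ n\ge2,\qquad\text{or}\qquad(d_0,d_1)=(q,3),\ q\in\{3,4,5\}.$$

### 3.3 Lens spaces

Take the genus one splitting with one meridian disc on each side and no handle discs. The meridians $m_0,m_1$ intersect essentially. Every word for $N_0$ has a lift that runs back and forth along a curve parallel to $m_1$, apart from its first and last pieces. This lift crosses $m_1$ a bounded number of times. Words for $N_1$ have lifts by symmetry. This proves Theorem 3.1 for lens spaces.

### 3.4 Three exceptional orbits

Divide the quotient sphere into three discs that meet pairwise along arcs, with one exceptional orbit over each. Their preimages are solid tori $W_0,W_1,W_2$, whose cores have orders $d_0,d_1,2$. Let $\mathcal A=W_0\cap W_1$, an annulus.

The solid torus $W_2$ is foliated by meridian discs that are permuted by the action. Each is a *square*, with sides alternately on $W_0$ and $W_1$ and with corners on $\partial\mathcal A$.

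For $i=0,1$, choose a circle-valued function $\theta_i$ on $W_i$ that grows at unit speed along orbits and is constant on the sides of squares. Its level sets are meridian discs bounded by $2d_i$-gons. In each of these polygons, sides of squares alternate with *rungs*, which are arcs crossing $\mathcal A$.

Consider the integral of $d\theta_1-d\theta_0$ along a path in $\mathcal A$ with ends on $\partial\mathcal A$. It is $0$ if the ends lie on the same boundary circle. Otherwise it is $\pm f$, according to the direction of crossing, for a constant $f$. If $f$ were zero, $M$ would carry a closed one-form positive on the orbits, which is impossible. We rescale the speed of the action so that $f=1$.

Let $\delta$ be the period of the action divided by $20d_0d_1$. Select one square and its translates by $\delta\mathbb Z$. Their sides on $W_i$ are exactly the sides of finitely many polygons, spaced $\delta$ apart, which we call *floors*. The same holds with $10\delta$ in place of $\delta$. Evaluating $\theta_0$ and $\theta_1$ at corners therefore shows that $1/10\in\delta\mathbb Z$.

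Cut $W_2$ into boxes along the selected squares and their translates by $\delta/2$. Attach the boxes alternately to $W_0$ and $W_1$ as one-handles. This gives a Heegaard splitting $N_0\cup N_1$ whose surface $F$ contains $\mathcal A$ and the selected squares.

The handle discs of $N_i$ are the co-cores of its boxes. The other discs are level sets of $\theta_i$ missing these boxes, one between each two consecutive floors. We put $D_\pm$ next to two corners, outside $\mathcal A$ and the sides.

Write $(a,R)\Rightarrow_i(b,R')$ if there is a constant $C$ such that, for all $T$, each word of $\mathcal W_i(T,a,R)$ has a lift homotopic to a path following a word of $\mathcal W_{1-i}(T+C,b,R')$. We call $a$ and $b$ *weights*.

**Lemma 3.4.** *Let $d=d_i$.*

1. *If $a\ge(\frac d2-1)b+\frac d2$, then $(a,\delta)\Rightarrow_i(b,\delta)$.*
2. *Suppose that one of the following holds:*
$$a\ge\Big(\frac d2-1\Big)(b+1);\qquad b\ge1\ \text{ and }\ a\ge\max\Big\{1,\ 1-b+\frac{d(b^2-1)}{2b}\Big\};\qquad b=1.$$
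*Then for every $R'$ and all sufficiently large $R$, we have $(a,R)\Rightarrow_i(b,R')$.*
3. *For every $R'$ there are $a_*$ and $c>0$ such that $(a_*,\delta)\Rightarrow_i(\frac12,R')$ holds with $(1-c)T+C$ in place of $T+C$.*

*Proof.* **Step I: the lifts.** The handle crossings divide a word into *runs*. A run is a walk up and down the floors of $W_i$. Let $u$ be its net increment of $\theta_i$.

A handle crossing lifts to either of the two sides of its square that lie on $W_{1-i}$. We call these the two *lanes*. They end at the two endpoints of one side of a floor.

We lift a run to a path that moves between floors along $\partial\mathcal A$, and at some floors travels along part of the polygon. If it travels less than a full turn each time, its pieces are simple after a small perturbation. The action identifies successive polygons. So the lift determines a *route* in a single $2d$-gon, from an endpoint of the entry side to an endpoint of the exit side. Our routes always travel in one direction.

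Suppose the route contains $k$ sides and $n$ rungs. The sides are the handle crossings of the new word. They cut the lift into $k+1$ paths in $\mathcal A$. If the $j$-th path has $\theta_i$-increment $u_j$, its $\theta_{1-i}$-increment is $u_j+\phi_j$. Here $\phi_j=\pm1$ if the path contains a rung, and $\phi_j=0$ otherwise. After a homotopy in $\mathcal A$, this path takes time $|u_j+\phi_j|$.

The sign of $\phi_j$ depends only on the direction of the route. Call the direction *favorable* if this sign is opposite to that of $u$, choosing arbitrarily when $u=0$.

**Step II: the timing.** There are two ways to time a run.

(a) A route shorter than a full turn can be traversed entirely at the last floor. This takes time at most $|u|+n+kb$, plus at most $kR'$ of waiting. No waiting is needed when $R'=\delta$.

(b) Suppose $|u|\ge(k+1)(R'+1)$. We can choose the floors at which sides are crossed so that each $u_j$ has the sign of $u$, each $|u_j|\ge1$, and each side is reached at a multiple of $R'$. Indeed, the run visits all intermediate floors in order, and $|u_j|<R'+1$ suffices for all but the last path. The time is then exactly
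$$|u|+kb\mp n,$$
with the minus sign for the favorable direction. We call $kb\mp n$ the *excess*.

A run is *long* if $|u|\ge(d+1)(R'+1)$. By (a), there is $C_0=C_0(d,b,R')$ such that, for any choice of lanes, every short run can be done in time $C_0$ and every run in time $|u|+C_0$. For items 1 and 2 we use the latter bound on the first and last runs.

In the old word, every other run, together with the preceding handle crossing, takes time at least $\max\{|u|+a,R\}$. So for item 2 we take $R\ge C_0$, and it remains to make the average excess of the long runs at most $a$.

**Step III: the choice of lanes.** The *natural route* of a lane moves away from the entry side and stops at the first endpoint of the exit side. If these two sides differ, the two natural routes have opposite directions. They contain $\lambda$ and $d-\lambda$ rungs, where $1\le\lambda\le d-1$, and each has one side fewer than it has rungs. If the two sides coincide, the natural routes are constant. In both cases the two routes leave by different lanes. A route can *switch* lanes by crossing the exit side.

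Choose the lanes at random, so that the favorable lane enters each run with probability $\frac12+t$. Natural routes produce the distribution required for the next run, or its reverse. So the requirement can be met by switching with total probability at most $2t$.

Let $\lambda$ refer to the favorable lane. When the entry and exit sides differ, the expected excess is at most
$$\Big(\frac12+t\Big)\big((b-1)\lambda-b\big)+\Big(\frac12-t\Big)\big((b+1)(d-\lambda)-b\big)+2tb. \tag{3.1}$$
When they coincide, it is at most $2tb$. We use three choices.

- For $t=0$, (3.1) equals $\frac d2(b+1)-\lambda-b\le(\frac d2-1)(b+1)$.
- For $t=1/(2b)$, (3.1) equals $1-b+d(b^2-1)/(2b)$, and $2tb=1$.
- For $b=1$ and $t=\frac12$, (3.1) vanishes. When the two sides coincide, we make any necessary switch by going around the polygon in the favorable direction, which has excess $-1$.

Some choice of lanes does at least as well as the expectation. This proves item 2.

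For item 1, take $t=0$ and use (a). The expected number of rungs is at most $d/2$, and that of sides is at most $d/2-1$.

For item 3, route each long run in the favorable direction and add $\nu$ full turns. Take $\nu$ maximal subject to $(d\nu+d+1)(R'+1)\le|u|$. Since $b=\frac12$ and $k\le n+1$, the excess is at most $(1-d\nu)/2$. So every run takes time at most $(1-c)|u|+C_1$, where $c=1/(2R'+2)$ and $C_1=C_1(d,R')$. Choose $a_*\ge C_1/(1-c)$. ∎

*Proof of Theorem 3.1.* Start in $N_1$. Item 3 gives weight $\frac12$ in $N_0$, and item 2 then gives weight $1$ in $N_1$. We claim that finitely many further uses of item 2 lead to a weight in $N_1$ from which item 1 alone produces arbitrarily large weights.

If $d_1=2$, weight $1$ already has this property. Item 1 allows any weight in $N_0$, and then any weight in $N_1$.

Let $d_1=3$ and $d_0\le5$. From weight $a\ge1$ in $N_1$, the first condition of item 2 gives weight $2a-1$ in $N_0$. The second condition then gives weight $a'=a+\frac1{10}$ in $N_1$, because
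$$(2a-1)-\Big(1-a'+\frac{5(a'^2-1)}{2a'}\Big)=\frac{a'}2+\frac5{2a'}-\frac{11}5\ \ge\ \sqrt5-\frac{11}5>0 .$$
Repeat until $a=12$. From then on, item 1 gives weight $2a-3$ in $N_0$. It then gives $a+\frac1{10}$ in $N_1$, since $2a-3\ge\frac32(a+\frac1{10})+\frac52$. This proves the claim.

Choose the spacings $R$ for the uses of item 2 from last to first, starting with $R'=\delta$. This determines $a_*$ and $c$ in item 3. Finally, apply item 1 until the weight in $N_1$ is at least $a_*$.

By Lemma 3.3, every graph following $\mathcal W_1(T,a_*,\delta)$ is thus dominated by one following $\mathcal W_1((1-c)T+C,a_*,\delta)$. The constants $c$ and $C$ do not depend on $T$, so iteration brings $T$ below a fixed value. ∎

## 4 Uniform fragmentation

We still assume that $\pi_1(M)$ is finite, so that $M$ is spherical. Fix a geodesic triangulation with one-skeleton $K$, and put $H=M\setminus K$. Let $\mathcal D$ consist of the open triangles not crossed by a fixed maximal tree of the dual graph. Then $H$ is an open handlebody and $O=H\setminus\mathcal D$ is an open ball.

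Fix disjoint collars of the discs of $\mathcal D$. For $h\in\operatorname{Diff}_c(H)$, let $|h|$ be the word length with respect to maps supported in $O$ or in one collar.

These generators have bounded norm $\|\cdot\|$. To see this, push the support away from the vertices and then from the edges, into a fixed compact handlebody $H_0$, preserving $\mathcal D$. The push has bounded norm. A further push of bounded norm brings the support into one of finitely many fixed balls.

### 4.1 Isotopies in the handlebody

**Proposition 4.1.** *For every $\varepsilon>0$ there is $C_\varepsilon$ with the following property. For every curve $X\subset H$ and every $h\in\operatorname{Diff}_c(H)$, there is $g\in\operatorname{Diff}(M)$ with*
$$g(X)=h(X),\qquad\|g\|\le C_\varepsilon+\varepsilon|h|.$$

*Proof.* At bounded cost we may assume that all curves are generic. Write $X\sim X'$ if the two curves are isotopic through curves transverse to $\mathcal D$. Such an isotopy extends to an ambient one preserving $\mathcal D$. Its time-one map is a product of one map in each collar and one in $O$, so it has bounded norm.

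For a co-oriented disc $D$ of $\mathcal D$, write $X\to_DX'$ if $X'$ is equivalent to the result of pushing fingers of $X$ through $D$ along disjoint arcs in $O$.

**Step I: reduction to finger moves.** We show that some curve $Y$ is reached from both $X$ and $h(X)$ by at most $2|h|$ arrows.

A generator supported in $O$ preserves equivalence classes. A generator supported in a collar $D\times\mathbb R$ is conjugate to one supported in $O$, by a translation $\sigma$ that is cut off far away. So consider $X'=\sigma(X)$, where $\sigma$ carries the slab $D\times[-L,0]$ across $D$.

At each local maximum of $X$ in the slab, push a vertical finger up through $D$. At each local minimum in the slab, push one down below the slab. The resulting curve $Z$ stays transverse to $D$ during the translation, so $Z\sim\sigma(Z)$. Also $X\to_DZ$ and $X'\to_{\bar D}\sigma(Z)$, where $\bar D$ has the opposite co-orientation.

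Any two arrows leaving the same curve commute, since their arcs can be made disjoint. Completing these squares gives $Y$.

By inserting trivial arrows, we may assume that the co-oriented discs occur in a fixed cyclic order. It remains to realize a sequence $X_0\to\dots\to X_m$, with $m\le C|h|$, by a map of norm at most $C_\varepsilon+\varepsilon m$.

**Step II: straight fingers.** Write $H_0=\Sigma\times[0,1]$, where $\Sigma$ is a disc $P$ with bands attached and $\mathcal D$ cuts across the bands. Put $Q=P\times[0,1]$, and call the last coordinate the *height*. We use curves that run monotonically through the bands.

A *strip* $S$ is the product of $[0,1]$ with a thin oriented rectangle running along a band. Identify $P$ with a square whose top side is the entrance of $S$ and whose bottom side misses the bands. Projection to the top gives a tangle diagram of a curve in $Q$. The over-strand at a crossing is the one nearer the top.

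The *straight finger* at a marked point of the curve runs to the top at constant height, passes through $S$, and stops just after re-entering $Q$. Near and inside $S$, the heights of the fingers may vary as long as their order is preserved. This does not change the equivalence class.

The following claim is a form of the stable uniqueness of bridge positions, compare [Ha].

*Claim. Let $X\sim X'$ by an isotopy missing $S$. Any generic finite set of marks on $X'$ can be enlarged, and matched with a set of marks on $X$, so that pushing the straight fingers gives equivalent curves.*

As usual, the arcs of a diagram end at undercrossings. A mark can slide along its arc. It can also slide under a crossing if the over-strand has a mark there. Its finger then passes between the two legs of the other finger, whose tip we place farther out.

Call a marking *full* if every arc containing an overcrossing has a mark. Keeping one mark on each such arc, we can move the remaining marks anywhere on their components. So all full markings with the same number of marks on each component give equivalent curves.

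The given isotopy changes the diagram by planar isotopies, Reidemeister moves, and moves that create or remove a crossing at the boundary. Use sufficiently many marks on each component. Before each move, clear the marks from the small disc in which it occurs, and place a mark on each strand leaving that disc.

An arc contained in this disc has no overcrossing, either before or after the move. So the marking stays full, and the move does not touch the fingers. This proves the claim. The new isotopy meets the bands only in $S$ and where the old one did.

**Step III: replacing the arrows by straight fingers.** Choose disjoint strips $S_1,\dots,S_m$ for the arrows, and arrange that $X_0$ misses them. We construct representatives $X_j$ of the given classes and maps $\Phi_j,\Phi'_j$ such that
$$\Phi_j(X_0)\sim\Phi'_j(X_j) \tag{4.1}$$
by an isotopy missing the later strips. Each of the two maps is a composition of $j$ rounds of straight finger moves, through $S_1,\dots,S_j$ in this order.

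If each round is much thinner than the previous ones, $\Phi'_j$ is supported in a regular neighborhood of a graph that meets $X_j$ in finitely many points. So the arcs defining the next arrow can be isotoped off this support, preserving $X_j$.

Then $X_{j+1}$ is obtained by a map $v$ of $Q$, which commutes with $\Phi'_j$, followed by straight fingers through $S_{j+1}$ at the ends of these arcs. Apply the claim to $\Phi_j(X_0)\sim\Phi'_j(vX_j)$, with these ends marked. The marks on the left define the next round of $\Phi$. The additional marks on the right define the next round of $\Phi'$. This gives (4.1) for $j+1$.

**Step IV: packing $\Lambda$ rounds into two factors.** Let $\Lambda$ be a multiple of the period of the cyclic order. Fix disjoint strips $S^1,\dots,S^\Lambda$, and take $S_j\subset S^t$ when $j\equiv t\pmod\Lambda$.

We define families $\mathcal J_t$ of disjoint closed intervals in $(0,1)$, starting with $\mathcal J_0=\emptyset$. We call $P\times J$ the *layer* of $J$. To obtain $\mathcal J_t$, first add to $\mathcal J_{t-1}$ one new interval in each of its gaps. Then, for each interval $J$ now present, add a further new interval $J^*$, keeping the $J^*$ in the same order as the $J$. Join the layer of $J$ to that of $J^*$ by a tube running through the full width of $S^t$.

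Let $A$ be the union of all layers and tubes up to $t=\Lambda$. It is a thickened forest and depends only on $\Lambda$.

Consider round $t$ in a block of $\Lambda$ rounds. A finger that starts in a layer of $\mathcal J_{t-1}$ can be taken inside $A$. A finger that starts in a gap first moves, within that gap, into the new layer there, and then continues inside $A$. Its first part is supported in $Q$, away from the layers and tubes used earlier in the block. Commuting these first parts to the right shows that the whole block lies in $\operatorname{Diff}_c(A)\operatorname{Diff}_c(Q)$.

An isotopy fixing $A$ moves $Q$ into a thin neighborhood of the layers and one segment $\{x\}\times[0,1]$. Shrink the layers to small balls and join the components of $A$ by arcs. We obtain a pair as in Lemma 3.2(1).

By Theorem 3.1 there is therefore $g_\Lambda$ with $g_\Lambda(A)\subset A_0$ and $g_\Lambda(Q)\subset B_0$, where the balls $A_0,B_0$ **do not depend on $\Lambda$**. By (F1),
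$$\|\Phi_m\|,\ \|\Phi'_m\|\le2\|g_\Lambda\|+C\lceil m/\Lambda\rceil ,$$
with $C$ independent of $\Lambda$. Together with (4.1), this proves the proposition once $\Lambda$ is large. ∎

### 4.2 Isotopies in $M$

For an unknotted curve $X$, let $\kappa(X)$ be the least norm of a diffeomorphism carrying $X$ into $O$.

**Proposition 4.2.** *The function $\kappa$ is bounded.*

*Proof.* We use one more elementary fact.

- **(F3)** If $h$ is supported in disjoint tubes in $H$, each meeting $\mathcal D$ in at most $k$ cross-sections, then $|h|\le C(k+1)$.

Indeed, all the tubes can be retracted into $O$ simultaneously, one crossing at a time.

**Step I: decomposition into flows.** In projective charts the triangulation is linear. Choose $\mathcal U$ so fine that each of its balls is carried into $O$ by the time-one map of a field that is parallel to a constant vector in such a chart. Choose that vector transverse to all triangles.

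Put $m=\kappa(X)$. Then $X$ is carried into $O$ through curves $X_0,\dots,X_n$ with $n\le3m$. Each step is supported in $O$, or is one of these flows, or is the inverse of one.

We allow small perturbations between steps, each of bounded cost. We may then assume that the curves miss $K$, and that the track of each flow step meets $K$ transversally in finitely many points. We may also assume that each such point misses the later tracks, and that the flow lines through these points are generic.

If one of our fields is multiplied by a cutoff vanishing near $K$, its time-one map has bounded $|\cdot|$, independently of the cutoff. To see this, split the field into three commuting fields supported in thin columns, as in Lemma 2.1, and apply (F3).

**Step II: an isotopy that does not cross $K$.** We construct, for each $j$, a family $\Gamma_j$ of disjoint arcs in $H$ starting on $X_j$. Each arc ends on a small disc that meets $K$ once. The arcs and discs have two properties.

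1. $\Gamma_j\subset h'_j(O)$ for some $h'_j$ with $|h'_j|\le Cj$.
2. For every neighborhood of $\Gamma_j$, there is $h_j$ with $|h_j|\le Cj$ such that $h_j(X_0)$ is the band sum of $X_j$ with the boundaries of the discs, along bands in that neighborhood.

Each disc is chosen so small that it misses the later tracks, the flow lines through later crossing points, and the supports of later steps in $O$. For a step supported in $O$, we apply the step to everything.

Consider a flow step. After a small perturbation, the old arcs miss thin columns around the flow lines through the new crossing points. Cut off the field near $K$ and near the old discs. We leave it unchanged on the track of $X_j$, except very close to the new crossing points.

The cutoff flow takes $X_j$ to $X_{j+1}$ with one trailing finger in each column, hooked around $K$. Such a finger is a band sum with the boundary of a small disc, along a segment of the flow line. Let $\Gamma_{j+1}$ consist of these segments and the images of the old arcs. By (F3), the new bands can be made as thin as desired at bounded cost. Taking the old bands thin enough gives property 2.

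For property 1, choose the new discs so small that the new arcs end in short segments of $O$ on which $h'_j$ is the identity. Apply the cutoff flow with the field switched off in the columns. Then stretch these short segments along the new arcs. By (F3), this adds a bounded amount to $|h'_j|$.

**Step III: conclusion.** Choose a curve $\beta\subset O$ containing $h_n'^{-1}(\Gamma_n)$. Proposition 4.1 gives $g'$ with $g'(\beta)=h'_n(\beta)$, so $\Gamma_n\subset g'(O)$. Take $h_n$ with bands in $g'(O)$, and use Proposition 4.1 again to find $g$ with $g(X_0)=h_n(X_0)$. Both $g$ and $g'$ have norm at most $C_\varepsilon+C\varepsilon m$.

Starting from $g(X_0)$, pull the curve across the small discs. By (F2) this has bounded norm. Then retract the fingers by a map supported in $g'(O)$, which has norm at most $2\|g'\|+C$. We arrive at $X_n\subset O$. Hence
$$m\le3C_\varepsilon+3C\varepsilon m+C,$$
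with $C$ independent of $X$ and $\varepsilon$. Choosing $\varepsilon$ small bounds $m$. ∎

Every embedded arc lies on an unknotted curve. By Proposition 4.2, each arc in Lemma 2.1 therefore has a neighborhood $V_i=g_i^{-1}(O)$ with $\|g_i\|$ bounded. The norm is then uniformly bounded on the groups $\operatorname{Diff}_c(V_i)$, and so on all of $\operatorname{Diff}(M)$.

This proves that finiteness of $\pi_1(M)$ is sufficient in Theorem 1.2. Necessity is shown in the next section.

## 5 The diameter of $\operatorname{Diff}(M)$

Now $M$ is any closed connected three-manifold. We use the Sobolev–Slobodeckij norms of [BM]. By right invariance, the function $\ell(f)=\operatorname{dist}_{s,p}(\mathrm{id},f)$ is symmetric and subadditive.

**Lemma 5.1.** *If $s<1+3/p$, then $\ell(f)\le C\|f\|$.*

*Proof.* We use the rescaling argument of [BM], with a contraction supported in a slightly larger ball. Identify a member of $\mathcal U$ with the unit ball $B_1$, in a chart containing $B_2$. Choose $\eta\in C_c^\infty(B_2)$ equal to $1$ on $B_1$, and put $u_t(x)=-\eta(e^tx)x$. By scaling,
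$$\|u_t\|_{W^{s,p}}\le Ce^{-(1+3/p-s)t}.$$
So the flow $\Psi_t$ of $u_t$ satisfies $\ell(\Psi_t)\le C$ for all $t\ge0$. On $B_1$ it equals $x\mapsto e^{-t}x$.

Let $f\in\operatorname{Diff}_c(B_1)$. The same scaling, applied to an isotopy from the identity to $f$, gives $\ell(\Psi_tf\Psi_t^{-1})\to0$ as $t\to\infty$. Hence $\ell(f)\le2C$. ∎

*Proof of Theorem 1.1.* Item 1 and positivity in all other cases are in [JM], and item 4 is in [BM]. Three cases remain.

**The case $s<1+3/p$ with $\pi_1(M)$ finite.** The diameter is finite by Lemma 5.1 and Section 4.

**The case $s>3/p$ with $\pi_1(M)$ infinite.** Here $W^{s,p}$ embeds in $C^0$. So $f$ has a lift to the universal cover that moves each point by at most $C(\ell(f)+1)$. Hence every lift of $f$ changes distances by at most twice that amount.

Push a point $x$ around a loop while keeping another point $y$ fixed. By choosing the loop, we can make the images of given lifts of $x$ and $y$ arbitrarily far apart. So $\ell$ is unbounded. This is the standard displacement argument, compare [MR].

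Taking $s<1+3/p$ and using Lemma 5.1, we see that $\|\cdot\|$ is unbounded too. This completes the proof of Theorem 1.2.

**The case $s\le3/p$.** By Lemmas 2.1 and 5.1, it suffices to move any embedded arc into a member of $\mathcal U$ by a map $g$ with $\ell(g)\le1$.

Choose coordinates in which the arc is the unit segment of the first axis. Since $sp\le3$ and $p>1$, points have zero $W^{s,p}$-capacity, a fact also used in [JM]. So there are $\eta\in C_c^\infty(B_r)$ with $\eta(0)=1$ and arbitrarily small norm.

Consider the field $\eta(x_1-t,x_2,x_3)\,\partial_1$ for $0\le t\le1$. Its flow preserves the axis, carries $0$ to $1$, and fixes $1+r$. It therefore maps the arc into $[1,1+r]$, at arbitrarily small cost. For small $r$ this segment lies in the interior of a member of $\mathcal U$. ∎

*Proof of Corollary 1.3.* By [MR, Theorem 1], $\operatorname{Homeo}_0(M)$ is coarsely bounded exactly when its fragmentation norm for a finite cover by balls is bounded. By [MR, Theorem 2], this fails when $\pi_1(M)$ is infinite.

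Let $\pi_1(M)$ be finite. In dimension three, $\operatorname{Diff}(M)$ is dense in $\operatorname{Homeo}_0(M)$ [Mu, Ce]. The fragmentation norm of $\operatorname{Homeo}_0(M)$ is bounded on a neighborhood of the identity [EK]. Theorem 1.2 therefore bounds it on the whole group.

Finally, Vlamis [Vl, Theorem 4.5] showed that the generating set of [MR] is bounded in every left-invariant metric, continuous or not. This gives the last assertion. ∎

## References

[Ba] A. Banyaga, *The Structure of Classical Diffeomorphism Groups*, Kluwer, 1997.

[BM] M. Bauer and C. Maor, Can we run to infinity? The diameter of the diffeomorphism group with respect to right-invariant Sobolev metrics, arXiv:1910.04834.

[Bö] L. Böke, Non-orientable surfaces have stably unbounded homeomorphism group, arXiv:2602.10707.

[BIP] D. Burago, S. Ivanov and L. Polterovich, Conjugation-invariant norms on groups of geometric origin, *Adv. Stud. Pure Math.* 52 (2008), arXiv:0710.1412.

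[CF] D. Calegari and M. Freedman, Distortion in transformation groups, *Geom. Topol.* 10 (2006).

[Ce] J. Cerf, *Sur les difféomorphismes de la sphère de dimension trois ($\Gamma_4=0$)*, Lecture Notes in Math. 53, Springer, 1968.

[EK] R. Edwards and R. Kirby, Deformations of spaces of imbeddings, *Ann. of Math.* 93 (1971).

[Ha] C. Hayashi, Stable equivalence of Heegaard splittings of 1-submanifolds in 3-manifolds, *Kobe J. Math.* 15 (1998).

[JM] R. Jerrard and C. Maor, Geodesic distance for right-invariant metrics on diffeomorphism groups: critical Sobolev exponents, arXiv:1901.04121.

[MR] K. Mann and C. Rosendal, Large scale geometry of homeomorphism groups, arXiv:1607.02106.

[Mi] E. Militon, Distortion elements for surface homeomorphisms, *Geom. Topol.* 18 (2014).

[MT] J. Morgan and G. Tian, *Ricci Flow and the Poincaré Conjecture*, Amer. Math. Soc., 2007.

[Mu] J. Munkres, Obstructions to the smoothing of piecewise-differentiable homeomorphisms, *Ann. of Math.* 72 (1960).

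[Or] P. Orlik, *Seifert Manifolds*, Lecture Notes in Math. 291, Springer, 1972.

[Ro] C. Rosendal, The geometrisation problem for topological groups, arXiv:2605.23806.

[Vl] N. Vlamis, Strongly bounded generation in transformation groups, arXiv:2510.07541.
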